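\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\bO}{\mathsf{O}}
\newcommand{\bV}{\mathsf{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\depth}{depth}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}

\begin{document}

\title{Asymptotic syzygies\\ and\\ Vertex operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

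\begin{abstract}
Ein and Lazarsfeld showed that, on a curve, the weight one syzygies $K_{p,1}(X,B;L)$ vanish for very positive $L$ exactly when the line bundle $B$ is $p$-very ample. Together with Yang, they asked whether the same is true in higher dimension. We prove that it is true on every smooth projective surface, for every $p$, and that it fails in every dimension greater than two. For surfaces, the statement was known for $p\le 3$. The main step lifts a consequence of the vertex operator formula of \cite{CNO} from the $K$-theory of Hilbert schemes to an exact sequence of modules.
\end{abstract}

\section{Introduction}

\subsection{}

The problem treated here grew out of the study of equations of algebraic curves. An account of its history may be found in \cite{ELs}.

Green and Lazarsfeld conjectured \cite{GL} that the gonality of a curve can be read off from the syzygies of any one embedding of large degree. Ein and Lazarsfeld \cite{EL} deduced this from a more general statement. For a line bundle $B$ on a smooth projective curve $X$, they proved that
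\begin{equation}\label{question}
K_{p,1}(X,B;L)=0 \ \text{ for } L\gg0
\quad\Longleftrightarrow\quad
B \text{ is $p$-very ample}\,.
\end{equation}
Both sides make sense in any dimension, and are defined in Section \ref{s_Kosz}.

\subsection{}

In higher dimension, Ein, Lazarsfeld, and Yang \cite{ELY} proved the vanishing under the stronger assumption that $B$ is $p$-jet very ample. They raised the question whether \eqref{question} remains true, see also \cite{ELs}. The gap between the two assumptions is large. On a surface, $p$-jet very ampleness forces $h^0(B)$ to be at least quadratic in $p$, while a $p$-very ample bundle may have only linearly many sections.

Agostini \cite{Ag} proved the implication from left to right in \eqref{question} in all dimensions. He proved the converse for smooth surfaces and $p\le 3$. To our knowledge, the converse has remained open both for surfaces with $p\ge4$ and in higher dimension.

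\subsection{}

We show that \eqref{question} holds for all smooth projective varieties of a given dimension if and only if that dimension is at most two.

The case of surfaces is Theorem \ref{T2} in Section \ref{s_surf}. It also gives the order of growth of $K_{p,1}$ when $B$ is not $p$-very ample. The counterexamples are in Theorem \ref{T3} in Section \ref{s_high}. They are smooth complete intersections with $B=\cO(1)$. One may take $p=25$ in dimension $\ge3$, $p=3$ in dimension $\ge4$, and $p=2$ in dimension $\ge5$.

\subsection{}

The proof in \cite{EL} is an application of Serre vanishing on the symmetric power of the curve. For a surface, one has to use the Hilbert scheme $X^{[n]}$, where $n=p+1$, and the difficulty is in the fibers of its map $\mu$ to the symmetric power. Agostini reduced the problem to the vanishing of $R^{k+1}\mu_*$ on the $k$-th symmetric power of the dual tautological bundle. The fibers have dimension up to $n-1$, so what is needed is a bound that depends on $k$ and not on $n$.

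We get this bound from an idea of Carlsson, Nekrasov, and Okounkov \cite{CNO}. They treat the tensor powers of the universal sheaf, for all $n$ and $k$ at once, as a single operator, and factor it into a creation and an annihilation part. Once the annihilation part is divided out, the $k$-th tensor power involves at most $k$ points. In Theorem \ref{T1}, we perform this division on modules instead of $K$-theory classes. The outcome is a resolution that reduces the required vanishing to $n\le k$, where it holds for dimension reasons.

\subsection{}

The proof of Theorem \ref{T1} rests on Haiman's theorems about polygraphs \cite{H1,H2}. Tensor powers of tautological bundles were studied by these means by Scala \cite{Sc}, whose methods are used in \cite{Ag}. The counterpart of Theorem \ref{T1} for Euler characteristics on projective surfaces is a theorem of Arbesfeld \cite{Ar}.

\section{Background}

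All varieties are over $\C$. We fix $p\ge0$ and put $n=p+1$.

\subsection{Koszul cohomology}\label{s_Kosz}

\subsubsection{}

Let $B$ and $L$ be line bundles on a smooth projective variety $X$. The group $K_{p,q}(X,B;L)$ is the cohomology at
$$
H^0(B\otimes L^q)\otimes\Lambda^pH^0(L)
$$
of the differential
\begin{equation}\label{partial}
\partial(b\otimes g_1\wedge\dots\wedge g_p)=
\sum_i(-1)^{i-1}\,bg_i\otimes g_1\wedge\dots\widehat{g_i}\dots\wedge g_p\,.
\end{equation}
We fix an ample line bundle $A$ and an arbitrary line bundle $A_0$, and set $L_d=A_0\otimes A^d$. The notation $L\gg0$ means $L=L_d$ with $d\gg0$.

The bundle $B$ is called $p$-very ample if $H^0(B)\to H^0(B\otimes\cO_Z)$ is surjective for every subscheme $Z\subset X$ of length $p+1$.

\subsubsection{}

The groups $K_{p,1}$ are governed by one sheaf on the symmetric power $X^{(n)}$, compare \cite{Ya,ELY,Ag}. Let $\pi:X^n\to X^{(n)}$ be the quotient by the symmetric group $S(n)$. The bundle $L^{\boxtimes n}$ descends to a line bundle $D_L$ on $X^{(n)}$. It is multiplicative in $L$, and is ample if $L$ is.

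Let $\cA\subset\pi_*\cO$ be the sheaf of anti-invariant functions. Let
$$
\cZ\subset\pi_*\bigoplus_{i=1}^n \mathrm{pr}_i^*B
$$
be the sheaf of anti-invariant tuples $(s_1,\dots,s_n)$ such that $s_i$ vanishes on the diagonal $\Delta_{ij}=\{z_i=z_j\}$ for all $j\ne i$. We define $\cQ$ by the exact sequence
\begin{equation}\label{defQ}
H^0(B)\otimes\cA\to\cZ\to\cQ\to0\,,\qquad
b\otimes\eta\mapsto\big(b(z_i)\,\eta\big)_i\,.
\end{equation}

\begin{Lemma}\label{L1}
For $d\gg0$ we have $K_{p,1}(X,B;L_d)\cong H^0(\cQ\otimes D_{L_d})$. Its dimension is eventually a polynomial in $d$ of degree $\dim\Supp\cQ$, and this polynomial is zero if and only if $\cQ=0$.
\end{Lemma}

\begin{proof}
We have $H^0(\cA\otimes D_L)=\Lambda^nH^0(L)$. A section of $\cZ\otimes D_L$ is determined by
$$
s_1\in H^0(B\otimes L)\otimes\Lambda^{n-1}H^0(L)\,,
$$
and the only condition on $s_1$ is that it vanish on $\Delta_{12}$. Up to nonzero factors, both the restriction to $\Delta_{12}$ and the map $b\otimes\eta\mapsto b(z_1)\eta$ are given by \eqref{partial}. So $K_{p,1}(X,B;L)$ is the cokernel of
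$$
H^0(B)\otimes H^0(\cA\otimes D_L)\to H^0(\cZ\otimes D_L)\,.
$$
Now apply Serre vanishing.
\end{proof}

\subsubsection{}

Let $U=\Spec R$ be an affine open subset of $X$ on which $B$ is trivial. By the same computation, the sections of $\cA$ over $U^{(n)}$ are $\Lambda^nR$, and those of $\cZ$ are the cycles in $R\otimes\Lambda^{n-1}R$. Here all products are over $\C$. The complex $(R\otimes\Lambda^\bullet R,\partial)$ is exact, a homotopy being the wedge product with $1\in R$. Hence
\begin{equation}\label{localQ}
H^0(U^{(n)},\cQ)=
\frac{R\otimes\Lambda^nR}
{H^0(B)\otimes\Lambda^nR+\partial\left(R\otimes\Lambda^{n+1}R\right)}\,.
\end{equation}

\subsection{Hilbert schemes of points}

\subsubsection{}

Now let $X$ be a surface. The Hilbert scheme $X^{[n]}$ is smooth of dimension $2n$. The Hilbert--Chow map
$$
\mu:X^{[n]}\to X^{(n)}
$$
is projective, with fibers of dimension at most $n-1$, see \cite{Nak}. The tautological bundle $B^{[n]}$ has fiber $H^0(B\otimes\cO_Z)$ at $Z$. We write $V=\cO^{[n]}$.

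The sets $U^{(n)}$, with $U$ affine and $B|_U$ trivial, cover $X^{(n)}$. Over each of them $B^{[n]}\cong V$, and $V$ is generated by its sections.

\subsubsection{}

The following description goes back to Voisin \cite{Vo}, see also \cite{Ag}.

\begin{Lemma}\label{L2}
We have $\cA=\mu_*\det V$ and $\cZ=\mu_*(B^{[n]}\otimes\det V)$. The first map in \eqref{defQ} is induced by the evaluation
\begin{equation}\label{ev}
H^0(B)\otimes\cO\to B^{[n]}\,.
\end{equation}
\end{Lemma}

\begin{proof}
We may assume $B$ trivial. Remove from $X^n$ and $X^{[n]}$ the loci where there are fewer than $n-1$ distinct points. They have codimension at least two, so sections of vector bundles are not affected. What remains of $X^{[n]}$ is the quotient by $S(n)$ of the blowup of what remains of $X^n$ along the diagonals. Let $E_{ij}$ be the exceptional divisors.

The pullback of $V$ to the blowup consists of the tuples $(s_1,\dots,s_n)$ with $s_i=s_j$ on $E_{ij}$. Hence the pullback of $\det V$ is $\cO(-\sum E_{ij})$, twisted by the sign character. Anti-invariant functions vanish on all diagonals, which proves the first claim.

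Sections of $V\otimes\det V$ are the anti-invariant tuples such that each $s_i$ vanishes on all diagonals and $s_i-s_j$ vanishes to second order on $\Delta_{ij}$. These tuples lie in $\cZ$. Conversely, take a section of $\cZ$. Then $s_i$ vanishes on $\Delta_{jl}$, for $j,l\ne i$, by anti-invariance. The function $s_i-s_j$ is invariant under the transposition $(ij)$ and vanishes on $\Delta_{ij}$, so it vanishes there to second order. The two maps visibly agree where all points are distinct.
\end{proof}

\subsection{Polygraphs}\label{s_poly}

\subsubsection{}

Write $\Hilb_n=(\C^2)^{[n]}$ and $[n]=\{1,\dots,n\}$. On $(\C^2)^n\times(\C^2)^k$ we use the coordinates $z_i=(x_i,y_i)$, $i\in[n]$, and $w_l\in\C^2$, $l\in[k]$. The polygraph is the reduced union of the linear subspaces
\begin{equation}\label{Zf}
Z_f=\{w_l=z_{f(l)} \text{ for all } l\}\,,\qquad f:[k]\to[n]\,.
\end{equation}
Let $R(n,k)$ be its coordinate ring, and put
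$$
\bO_n=\C[z_1,\dots,z_n]^{S(n)}\,,\qquad M(n,k)=R(n,k)^{S(n)}\,.
$$
The $\bO_n$-module $M(n,k)$ is finitely generated. We use two theorems of Haiman.
\begin{itemize}
\item[(H1)] The ring $R(n,k)$ is a free $\C[y_1,\dots,y_n]$-module \cite{H1}.
\item[(H2)] We have $H^0(\Hilb_n,V^{\otimes k})=M(n,k)$, and $V^{\otimes k}$ has no higher cohomology. This is the $S(n)$-invariant part of \cite[Theorem 2.1]{H2}.
\end{itemize}

\subsubsection{}

The variety $\Hilb_n$ is symplectic, and $\bO_n$ is Gorenstein of dimension $2n$ with trivial canonical module. Grothendieck duality and (H2) give
$$
H^i\big(\Hilb_n,(V^\vee)^{\otimes k}\big)=\Ext^i_{\bO_n}\big(M(n,k),\bO_n\big)\,.
$$
By the depth of a module we mean the minimum of its depths at maximal ideals. By local duality, for any $c\ge 0$,
\begin{equation}\label{depth}
H^{>c}\big(\Hilb_n,(V^\vee)^{\otimes k}\big)=0
\quad\Longleftrightarrow\quad
\depth M(n,k)\ge 2n-c\,.
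\end{equation}

\section{Tensor powers of the tautological bundle}

\subsection{}

We first explain how the formula of \cite{CNO} dictates the construction below. Let $\cI$ be the universal ideal sheaf. The kernels $\cI^{\boxtimes k}$ define an operator
$$
\bV:\bigoplus_n K_{GL(2)}(\Hilb_n)\to\prod_k K_{GL(2)\times S(k)}(\C^{2k})\,.
$$
When both sides are identified with symmetric functions, Theorem 2 of \cite{CNO} reads
\begin{equation}\label{CNO}
\bV=(-1)^{L_0}\,\mathsf{T}\;\Gamma_{\rm cr}\,\Gamma_{\rm an}\,.
\end{equation}
Here $(-1)^{L_0}\mathsf{T}$ preserves the degree, $\Gamma_{\rm cr}$ is multiplication by a fixed series, and $\Gamma_{\rm an}$ is the shift $p_j\mapsto p_j+1$ of the power sums. An equivalent identity for Macdonald polynomials is due to Garsia, Haiman, and Tesler \cite{GHT}.

Let $q,t$ be the weights of $x,y$. The vector
$$
\sum_n u^n\,[\cO_{\Hilb_n}]=\exp\sum_{j>0}\frac{u^j\,p_j}{j\,(1-q^j)(1-t^j)}
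$$
is an eigenvector of $\Gamma_{\rm an}$, with eigenvalue
$$
\sum_j u^j\,S^j\C[x,y]=\Big(\sum_j(-u)^j\,\Lambda^j\C[x,y]\Big)^{-1}.
$$
The other factors in \eqref{CNO} do not lower the degree. So, if we apply $\bV$ to this vector and divide by the eigenvalue, the component of degree $k$ becomes a polynomial in $u$ of degree at most $k$. The class of $V$ differs by a constant from minus the push-forward of $\cI$, and therefore
\begin{equation}\label{Euler}
\sum_j(-1)^j\,\chi(\Hilb_{n-j},V^{\otimes k})\cdot\Lambda^j\C[x,y]=0\,,\qquad n>k\,.
\end{equation}

Euler characteristics say nothing about depth. We therefore realize \eqref{Euler} by an exact complex. Its construction and the proof of exactness do not use \eqref{Euler} itself.

\subsection{}

For $T\subset[n]$, let $R_T$ be the coordinate ring of the reduced union of those subspaces \eqref{Zf} for which $f$ takes values in $T$. Then
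\begin{equation}\label{RT}
R_T\cong R(|T|,k)\otimes\C[z_i\,:\,i\notin T]\,.
\end{equation}
In particular, $R_\varnothing=0$ if $k>0$, while for $k=0$ each $R_T$ equals $\C[z_1,\dots,z_n]$.

Let $e_1,\dots,e_n$ be the standard basis of the permutation representation of $S(n)$. Let $\varepsilon_T$ be the wedge product of the $e_i$ with $i\notin T$, in increasing order. We set
$$
\widetilde C^j=\bigoplus_{|T|=n-j}R_T\otimes\varepsilon_T\,,\qquad
\delta(g\otimes\varepsilon_T)=\sum_{i\in T}g|_{T\setminus i}\otimes e_i\wedge\varepsilon_T\,,
$$
where $g\mapsto g|_{T\setminus i}$ is the restriction $R_T\to R_{T\setminus i}$. This is an $S(n)$-equivariant complex of $\C[z_1,\dots,z_n]$-modules. Let $C^\bullet(n,k)$ be its invariant part. By \eqref{RT},
\begin{equation}\label{Cj}
C^j(n,k)\cong M(n-j,k)\otimes\Lambda^j\C[x,y]\,.
\end{equation}
The ring $\bO_n$ acts here through the finite extension $\bO_n\subset\bO_{n-j}\otimes\bO_j$.

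\subsection{}

\begin{Theorem}\label{T1}
The complex $C^\bullet(n,k)$ is exact for $n>k$.
\end{Theorem}

\noindent
It is essential to take invariants: $\widetilde C^\bullet$ fails to be exact already for $n=2$ and $k=1$.

The proof occupies Section \ref{s_proof}.

\subsection{}

\begin{Corollary}\label{C1}
For any smooth projective surface, any $n$, and any $k\ge1$,
$$
R^i\mu_*\,(V^\vee)^{\otimes k}=0\,,\qquad i\ge k\,.
$$
Also, $R^i\mu_*\cO=0$ for $i>0$.
\end{Corollary}

\begin{proof}
The statement is local in the analytic topology of $X^{(n)}$, so we may replace $X$ by $\C^2$. The last claim is then (H2) with $k=0$. By \eqref{depth}, the first one says that
\begin{equation}\label{bound}
\depth M(n,k)\ge 2n-k+1\,.
\end{equation}
For $n\le k$ it is true, because the fibers of $\mu$ have dimension less than $k$.

For $n>k$ we use induction on $n$. The $\bO_j$-module $\Lambda^j\C[x,y]$ is a direct summand of $\C[z_1,\dots,z_j]$, so it has depth $2j$. Depth is additive in tensor products over $\C$ and is unchanged by restriction along finite ring extensions. Thus \eqref{Cj} gives
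$$
\depth C^j(n,k)\ge 2(n-j)-k+1+2j=2n-k+1\,,\qquad 1\le j\le n-1\,.
$$
By Theorem \ref{T1}, the sequence
$$
0\to M(n,k)\to C^1(n,k)\to\dots\to C^{n-1}(n,k)\to0
$$
is exact. The kernel of a surjection between modules of depth $\ge c$ has depth $\ge c$. Working from the right, we obtain \eqref{bound}.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{s_proof}

\subsection{}

For $k=0$, the differential is the wedge product with $e_1+\dots+e_n$ on $\C[z_1,\dots,z_n]\otimes\Lambda^\bullet\C^n$, and the complex is exact. So let $k\ge1$, hence $n\ge2$. We assume the theorem for all smaller $n$ and all $k$.

The plan is to confine the cohomology first to the small diagonal, then to the last term of the complex, and finally to compute it there.

\subsection{}

Let $\xi=\sum_\alpha n_\alpha P_\alpha$ be a point of $\Spec\bO_n$, where the $P_\alpha\in\C^2$ are distinct and there are at least two of them. Choose $z^\circ\in(\C^2)^n$ over $\xi$. This splits $[n]$ into subsets $N_\alpha$ of sizes $n_\alpha<n$. The completion of $C^\bullet(n,k)$ at $\xi$ is the $\prod_\alpha S(n_\alpha)$-invariant part of the completion of $\widetilde C^\bullet$ at $z^\circ$.

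Each $f:[k]\to[n]$ defines a decomposition
\begin{equation}\label{dec}
[k]=\bigsqcup_\alpha J_\alpha\,,\qquad J_\alpha=f^{-1}(N_\alpha)\,.
\end{equation}
Subspaces $Z_f$ with different decompositions are disjoint over a neighborhood of $z^\circ$. Fix a decomposition and a subset $T$. The union of the corresponding $Z_f$ is the product, over $\alpha$, of the analogous unions for the maps $J_\alpha\to T\cap N_\alpha$. This also holds scheme-theoretically, since a product of reduced schemes over $\C$ is reduced.

The exterior algebra and the differential factor in the same way. Hence the completion of $C^\bullet(n,k)$ at $\xi$ is a direct sum, over the decompositions \eqref{dec}, of completions of the complexes
$$
\bigotimes_\alpha C^\bullet(n_\alpha,|J_\alpha|)\,.
$$
Since $n>k$, in every summand we have $n_\alpha>|J_\alpha|$ for some $\alpha$. That factor is exact by induction, and therefore so is the tensor product.

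Thus the cohomology of $C^\bullet(n,k)$ is supported on the small diagonal $z_1=\dots=z_n$.

\subsection{}

The next step is a form of the acyclicity lemma of Peskine and Szpiro \cite{PS}. Put
$$
\bar y=\frac1n\sum_i y_i\,,\qquad v_j=\sum_i(y_i-\bar y)^j\,,\qquad
\fa=(v_2,\dots,v_n)\subset\bO_n\,.
$$
The ring $\C[y_1,\dots,y_n]$ is free over its subring of invariants $\C[\bar y,v_2,\dots,v_n]$. By (H1) and \eqref{RT}, each term $C^j=C^j(n,k)$ is a direct summand of a free $\C[v_2,\dots,v_n]$-module. So the local cohomology $H^i_\fa(C^j)$ vanishes for $i\ne n-1$. It follows that $R\Gamma_\fa(C^\bullet)$ has no cohomology in degrees less than $n-1$.

On the other hand, $\fa$ vanishes on the small diagonal. The cohomology modules of $C^\bullet$ are finitely generated, hence killed by a power of $\fa$. This gives $R\Gamma_\fa(C^\bullet)\simeq C^\bullet$, and so
$$
H^j(C^\bullet)=0\,,\qquad j<n-1\,.
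$$

\subsection{}

Since $C^n=0$, it remains to show that the cokernel of
$$
\delta:\widetilde C^{n-2}\to\widetilde C^{n-1}=\bigoplus_{i=1}^n\C[z_1,\dots,z_n]\,\gamma_i
$$
has no invariants. Here $\gamma_i=\pm\varepsilon_{\{i\}}$ is normalized by $e_i\wedge\gamma_i=e_1\wedge\dots\wedge e_n$, so that a permutation $\sigma$ acts by
\begin{equation}\label{sign}
\sigma\gamma_i=\mathrm{sgn}(\sigma)\,\gamma_{\sigma(i)}\,.
\end{equation}
For $g\in R_{\{i,j\}}$ we have
$$
\delta(g\otimes\varepsilon_{\{i,j\}})=\pm\big(g|_{\{i\}}\,\gamma_i-g|_{\{j\}}\,\gamma_j\big)\,.
$$
Taking $g=1$, we see that all $\gamma_i$ have the same class $\gamma$ in the cokernel. Taking for $g$ the two coordinates of $w_1$, we see that $\gamma$ is killed by $x_i-x_j$ and $y_i-y_j$. So the cokernel is spanned by multiples of $\gamma$ by symmetric polynomials. By \eqref{sign}, the group $S(n)$ acts on it by the sign character. As $n\ge2$, there are no invariants. \qed

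\section{Syzygies of surfaces}\label{s_surf}

\subsection{}

Let $X$ be a smooth projective surface. Let
$$
\Gamma_p(B)\subset X^{(n)}
$$
be the image under $\mu$ of the locus where \eqref{ev} is not surjective. It is closed, and it is empty exactly when $B$ is $p$-very ample. We claim that
\begin{equation}\label{supp}
\Supp\cQ=\Gamma_p(B)\,.
\end{equation}
The argument that derives this from a vanishing theorem follows \cite{Ag}.

\subsection{}

Suppose $\cQ$ vanishes at $\xi$. Over each $U^{(n)}$, the bundle $B^{[n]}\otimes\det V$ is generated by its sections. By Lemma \ref{L2}, the composition
$$
H^0(B)\otimes\mu^*\cA\to\mu^*\cZ\to B^{[n]}\otimes\det V
$$
is then surjective along $\mu^{-1}(\xi)$. It factors through \eqref{ev} twisted by $\det V$, so $\xi\notin\Gamma_p(B)$.

\subsection{}

Conversely, let us work over $U^{(n)}\setminus\Gamma_p(B)$, where we identify $B^{[n]}$ with $V$. There \eqref{ev} is a surjection of vector bundles. Let $N$ be its kernel. The Buchsbaum--Rim complex \cite[Appendix B.2]{Laz}, twisted by $\det V$, is a finite resolution
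$$
\dots\to G_2\to G_1\to G_0\to N\otimes\det V\to0\,,\qquad
G_k=\Lambda^{n+k+1}H^0(B)\otimes S^kV^\vee\,.
$$
Since $S^kV^\vee$ is a direct summand of $(V^\vee)^{\otimes k}$, Corollary \ref{C1} gives
$$
R^{k+1}\mu_*G_k=0\,,\qquad k\ge0\,.
$$
Hence $R^1\mu_*(N\otimes\det V)=0$, and the map
$$
H^0(B)\otimes\mu_*\det V\to\mu_*(B^{[n]}\otimes\det V)
$$
is onto. By Lemma \ref{L2}, this finishes the proof of \eqref{supp}. Combining it with Lemma \ref{L1}, we arrive at

\begin{Theorem}\label{T2}
Let $B$ be a line bundle on a smooth projective surface $X$, and let $p\ge0$. Then
$$
K_{p,1}(X,B;L_d)=0\quad\text{for }d\gg0
$$
if and only if $B$ is $p$-very ample. If $B$ is not $p$-very ample, then for $d\gg0$ the dimension of this group is a nonzero polynomial in $d$ of degree $\dim\Gamma_p(B)$.
\end{Theorem}

\section{Higher dimensions}\label{s_high}

\subsection{}

In dimension greater than two, the sheaf $\cQ$ can be nonzero at a point $n\cdot o$ of the small diagonal even when $B$ is $p$-very ample. We detect this on a family of graded subschemes supported at $o$.

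Let $P=\bigoplus P_j=\C[x_1,\dots,x_c]$. We regard $\varphi\in P_a^*$ as a functional on $P$ that vanishes in all other degrees. The largest ideal contained in its kernel is
$$
\Ann\varphi=\{g\,:\,\varphi(gP)=0\}\,.
$$
We call $\dim P/\Ann\varphi$ the length of $\varphi$.

Suppose we are given a smooth irreducible projective variety $Y$ of dimension $e\ge1$, a graded vector bundle $F=F_0\oplus\dots\oplus F_a$ of rank $n$ on $Y$, and a graded map
$$
\rho:P\otimes\cO_Y\to F\,.
$$
We assume that $a\ge2$, that $H=F_a$ is a line bundle, and that the following conditions hold.
\begin{itemize}
\item[(a)] At a general point of $Y$, the map $\rho$ is onto and its kernel is an ideal.
\item[(b)] The space $P_a$ generates $H$, and the resulting morphism from $Y$ to projective space is birational onto its image.
\item[(c)] The line bundle $\omega_Y\otimes H^e\otimes(\det F)^{-1}$ has a nonzero section $s$.
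\item[(d)] The cone of all $\varphi\in P_a^*$ of length $\le n$ has dimension at most $e+1$.
\end{itemize}

\begin{Proposition}\label{P1}
Given such data, for every $m\ge c$ there is a smooth complete intersection $X$ of dimension $m$ such that $B=\cO_X(1)$ is $(n-1)$-very ample and $\cQ\ne0$.
\end{Proposition}

\noindent
The proof is given in Sections \ref{s_res}--\ref{s_obs}.

\subsection{}\label{s_res}

We write $g$ in place of $\rho(g)$ for $g\in P_a$, and denote by
$$
D:\Lambda^nP\to H^0(Y,\det F)
$$
the map induced by $\rho$. By (a) and (c), we can choose $g\in P_a$ and $\eta\in\Lambda^nP$ so that
$$
\theta=s\,g\,D(\eta)\in H^0(\omega_Y\otimes H^{e+1})
$$
is nonzero. We claim that, for general $g_0,\dots,g_e\in P_a$,
\begin{equation}\label{notin}
\theta\notin W_a\cdot H^0(\omega_Y\otimes H^e)\,,\qquad
W_a=\langle g_0,\dots,g_e\rangle\,.
\end{equation}

Fix general $g_1,\dots,g_e$. By (b) and Bertini's theorem, their zero divisors meet transversally in a nonempty finite set $\{y_i\}$. The points $y_i$ have distinct images in projective space, and $\theta(y_i)\ne0$. Suppose $\theta=\sum g_j\theta_j$. By the global residue theorem \cite[Chapter 5]{GH}, the residues of the meromorphic form $\theta_0/(g_1\cdots g_e)$ at the points $y_i$ add up to zero. Since $\theta(y_i)=g_0(y_i)\,\theta_0(y_i)$, this says that
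$$
\sum_i\frac{c_i}{g_0(y_i)}=0\,,
$$
where the constants $c_i$ are nonzero and do not depend on $g_0$. The linear forms $g_0\mapsto g_0(y_i)$ are pairwise non-proportional, so the sum is a nonzero rational function of $g_0$. Thus the constructible set of tuples violating \eqref{notin} is not dense, as claimed.

A general $W_a$ has dimension $e+1$. By (d), we may also assume that
\begin{equation}\label{avoid}
\text{every nonzero $\varphi\in W_a^\perp$ has length greater than $n$.}
\end{equation}

\subsection{}

Fix $\nu>\max(a,n)$, and let
$$
\Sigma=\Spec\C[x_1,\dots,x_m]/\fm^\nu\,,\qquad\fm=(x_1,\dots,x_m)\,.
$$
Setting $x_{c+1}=\dots=x_m=0$ gives a surjection $\cO_\Sigma\to P/P_{>a}$. Let $W\subset\cO_\Sigma$ consist of the elements whose image has its component of degree $a$ in $W_a$.

The space $W$ surjects onto $\cO_\Sigma/I$ for every ideal $I$ of colength $\le n$. Otherwise some nonzero $\varphi\in W_a^\perp$ would vanish on the image of $I$. It would then have length $\le n$, contrary to \eqref{avoid}.

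Since $a\ge2$, the space $W$ contains $1,x_1,\dots,x_m$, so it embeds $\Sigma$ in a projective space. We embed the latter linearly in $\PP^r$, with $r$ large. Linear forms on $\PP^r$ restrict on $\Sigma$ exactly to $W$. Let $o$ be the support of $\Sigma$.

Let $X$ be the intersection of $r-m$ general hypersurfaces of large degree that contain $\Sigma$. It is smooth of dimension $m$ away from $o$, by Bertini's theorem. The same is true at $o$, because the tangent space to $\Sigma$ has dimension $m$. The scheme $\Sigma$ is contained in $\Spec\cO_{X,o}/\fm_o^\nu$, and the two have the same length, so they coincide. As $X$ is a complete intersection, the sections of $B=\cO_X(1)$ are restrictions of linear forms.

\subsection{}

We check that $B$ is $(n-1)$-very ample. A subscheme of $X$ of length $n$ has the form $Z=Z_0\sqcup Z_1$, where $Z_0\subset\Sigma$ and $o\notin Z_1$. Let $\ell$ be the length of $Z_1$. We have seen that $Z_0$ imposes independent conditions on linear forms. If $Z$ does not, then $\ell\ge1$ and $Z$ lies in some $\PP^{n-2}$.

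Let us count all such subschemes of $\PP^r$. For a given $Z_0$, the spaces $\PP^{n-2}$ containing it depend on at most $(\ell-1)r$ parameters. The choices of $Z_0\subset\Sigma$ and of $Z_1\subset\PP^{n-2}$ contribute at most $\kappa$ further parameters, where $\kappa$ does not depend on $r$.

Since the equations of $X$ have large degree, the inclusion $Z_1\subset X$ imposes $\ell(r-m)$ independent conditions on them. For $r>\kappa+nm$ we have
$$
\ell(r-m)>(\ell-1)r+\kappa\,.
$$
So a general $X$ contains no such $Z$.

\subsection{}\label{s_obs}

Let $U=\Spec R$ be the affine chart of $X$ defined by a linear form that restricts to $1\in W$. This form trivializes $B$ on $U$. Through the surjection $R\to\cO_\Sigma\to P/P_{>a}$ we may apply $\rho$ to $R$ and $D$ to $\Lambda^nR$. Let $b_a\in P_a$ be the component of degree $a$ of the image of $b\in R$. Consider the map
$$
\Psi:R\otimes\Lambda^nR\to H^0(\omega_Y\otimes H^{e+1})\,,\qquad
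b\otimes\eta'\mapsto s\,b_a\,D(\eta')\,.
$$

This map kills $\partial(R\otimes\Lambda^{n+1}R)$. Indeed, for general $y\in Y$ the fiber $F_y$ is an $n$-dimensional quotient algebra of $R$, by (a). The value of $\Psi$ at $y$ factors through $F_y\otimes\Lambda^nF_y$. The differential $\partial$ commutes with algebra homomorphisms, and $\Lambda^{n+1}F_y=0$.

By construction, $\Psi$ sends $H^0(B)\otimes\Lambda^nR$ into $W_a\cdot H^0(\omega_Y\otimes H^e)$, while its full image contains $\theta$. By \eqref{notin}, the quotient \eqref{localQ} is nonzero. This proves Proposition \ref{P1}. \qed

\subsection{}

The first two examples have $a=2$. A nonzero $\varphi\in P_2^*$ is a quadratic form on $P_1$, and its length is its rank plus two.

For $c=5$ and $n=3$, take $Y=\PP^4$ and $F=\cO\oplus\cO(1)\oplus\cO(2)$. Conditions (a) and (b) are clear. The bundle in (c) is $\cO(-5+8-3)=\cO$. Forms of rank $\le1$ make up a cone of dimension $5=e+1$.

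For $c=4$ and $n=4$, let $Q$ be the universal bundle on the Grassmannian of rank two quotients of $P_1$. Let $Y$ be the bundle of rank one quotients $S^2Q\to H$, so that $e=6$, and let $F=\cO\oplus Q\oplus H$. The variety $Y$ maps birationally onto the variety of quadrics of rank $\le2$, which gives (b) and (d). Condition (a) is clear. We have
$$
\omega_Y=H^{-3}\otimes(\det Q)^{-1}\,,\qquad\det F=H\otimes\det Q\,.
$$
So the bundle in (c) is $H^2\otimes(\det Q)^{-2}$, and the discriminant of $S^2Q\to H$ is a nonzero section of it.

\subsection{}

For $c=3$ we take $a=6$ and $n=26$. We identify $P_j$ with $H^0(\PP^2,\cO(j))$. Let $Y$ be the bundle of rank one quotients
$$
\cO(6)^{[6]}\to H
$$
over the Hilbert scheme of six points in $\PP^2$. Thus $e=12+5=17$. The space $P_6$ generates $\cO(6)^{[6]}$, so we get a surjection $\varphi:P_6\otimes\cO_Y\to H$. Put
$$
F_j=
\begin{cases}
P_j\otimes\cO_Y\,,&j=0,1,2\,,\\
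\cO(3)^{[6]}\,,&j=3\,,\\
P_{6-j}^*\otimes H\,,&j=4,5,6\,.
\end{cases}
$$
The map $\rho$ is the identity for $j\le2$, the evaluation for $j=3$, and $g\mapsto\varphi(g\,\cdot\,)$ for $j\ge4$. The ranks of the $F_j$ are
\begin{equation}\label{HF}
(1,3,6,6,6,3,1)\,,
\end{equation}
and they add up to $26$.

At a general point of $Y$, the functional $\varphi$ is a linear combination, with nonzero coefficients, of the evaluations at a set $Z$ of six general points. The evaluation $P_j\to\C^6$ is injective for $j\le2$ and surjective for $j\ge2$. Hence $\Ann\varphi$ is zero in degrees $\le2$, and in degree $3$ it consists of the cubics through $Z$. By duality, $P_j\to P_{6-j}^*$ is onto for $j=4,5,6$. So $\rho$ is onto with kernel $\Ann\varphi$, which is (a). The cubics through $Z$ cut out $Z$, so $\varphi$ determines $Z$. This gives (b).

To check (c), we write line bundles additively. Let $h$ and $\lambda$ be the pullbacks to $Y$ of $\mu^*D_{\cO(1)}$ and $\det V$. Then $\det\cO(j)^{[6]}=jh+\lambda$, and the canonical class of the Hilbert scheme is $-3h$. Therefore
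$$
\omega_Y=-6H+(6h+\lambda)-3h\,,\qquad\det F=10H+3h+\lambda\,.
$$
The bundle in (c) is $\omega_Y+17H-\det F=H$, which has nonzero sections.

\subsection{}

It remains to check (d), that is, that the $\varphi\in P_6^*$ of length $\le26$ depend on at most $18$ parameters. Let $h_j=h_{6-j}$ be the Hilbert function of $P/\Ann\varphi$.

If $h_2\le5$, then $\varphi$ vanishes on $gP_4$ for some conic $g$. Such $\varphi$ depend on at most $5+(28-15)=18$ parameters.

If $h_2=6$, then the length of $\varphi$ is $20+h_3$, so $h_3\le6$. We use two theorems about graded Gorenstein quotients of finite length of a polynomial ring in three variables. Their Hilbert functions are unimodal \cite{St}, and those with a given Hilbert function form an irreducible family \cite{Di}. By the first theorem, $(h_j)$ is the sequence \eqref{HF}. By the second, it suffices to bound the tangent space to this family of functionals at one point. We take a general $\varphi$ coming from $Y$.

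The symmetric form $(g,g')\mapsto\varphi(gg')$ on $P_3$ has rank $6$ throughout the family. So a tangent vector to the family vanishes on all products of two elements of the kernel. The kernel consists of the cubics through $Z$. These map the plane onto a cubic surface in $\PP^3$, which lies on no quadric. Hence their products span a space of dimension $10$, and the tangent space has dimension at most $28-10=18$.

\subsection{}

Applying Proposition \ref{P1} and Lemma \ref{L1} to the three examples, we obtain

\begin{Theorem}\label{T3}
Suppose that $m\ge3$ and $p=25$, or $m\ge4$ and $p=3$, or $m\ge5$ and $p=2$. Then there is a smooth complete intersection $X$ of dimension $m$ such that $B=\cO_X(1)$ is $p$-very ample, but
$$
K_{p,1}(X,B;L_d)\ne0\quad\text{for all }d\gg0\,.
$$
\end{Theorem}

\section{Applications}

For curves, the gonality theorem is the case $B=\omega_X$ of \eqref{question}. Theorem \ref{T2} has a similar consequence for the equations of a surface. Suppose that $H^1(X,\cO)=0$, and put $r_d=h^0(L_d)-1$. For $d\gg0$, Green's duality theorem \cite{Gr} gives
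$$
K_{r_d-2-p,\,2}(X,\cO;L_d)^*\cong K_{p,1}(X,\omega_X;L_d)\,.
$$

\begin{Corollary}
Let $X$ be a smooth projective surface with $H^1(X,\cO)=0$. Then $K_{r_d-2-p,\,2}(X,\cO;L_d)=0$ for $d\gg0$ if and only if $\omega_X$ is $p$-very ample.
\end{Corollary}

To compare Theorem \ref{T2} with the criterion of \cite{ELY}, let $X$ be a K3 surface whose Picard group is generated by an ample bundle $B$. By a theorem of Knutsen \cite{Kn}, this bundle is $p$-very ample if and only if $B^2\ge4p$. Hence, for $d\gg0$,
$$
K_{p,1}(X,B;L_d)=0\quad\Longleftrightarrow\quad p\le B^2/4\,.
$$
Jet ampleness requires $\binom{p+2}{2}\le h^0(B)=B^2/2+2$, so it can give the vanishing only for $p$ up to about $\sqrt{B^2}$.

We do not claim that the values of $p$ in Theorem \ref{T3} are minimal in dimensions three and four. It is natural to ask for the first $p$ at which \eqref{question} fails on a threefold.

\end{document}
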